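\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\twr}{twr}

\title{Higher transitions in the Erd\H{o}s--Hajnal problem on order-size pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r_k(s,t;n)$ be the least $N$ such that every $k$-uniform hypergraph on $N$ vertices has $s$ vertices spanning at least $t$ edges or an independent set of size $n$. In 1972 Erd\H{o}s and Hajnal conjectured that, as $t$ increases, this function passes through towers of heights $1,2,\dots,k-1$, jumping from each height to the next at a well-defined value of $t$. For $s\ge k+2$ only the first jump had been located. We prove the conjecture for all but $O(s-k)$ of the $k-2$ jumps, and we find these jumps exactly: the one from height $L$ to height $L+1$ occurs right after $t=\binom{L+s-k}{L}$. We also determine, for all $k$, $s$ and $t\le\frac12\binom sk$, the difference between $k$ and the tower height up to an absolute constant factor. It follows that the Erd\H{o}s--Hajnal-type theorem of Arnold, Gishboliner and Sudakov is best possible, up to a bounded number of iterated logarithms, for every order-size pair to which it applies.
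\end{abstract}

\section{Introduction}

By Ramsey's theorem, every large $k$-uniform hypergraph ($k$-graph for short) has a large \emph{homogeneous set}, meaning a clique or an independent set. The quantitative bounds involve the tower function, defined by $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$, and the $i$-times iterated logarithm $\log_{(i)}$. Erd\H{o}s and Rado \cite{ER} showed that for $k\ge3$, any $\twr_k(O(n))$ vertices contain a homogeneous set of size $n$. If cliques have bounded size, then $\twr_{k-1}(n^{O(1)})$ vertices suffice. Constructions based on the stepping-up method of Erd\H{o}s and Hajnal (see \cite{GRS}) show that the second bound has the correct height \cite{MSoff,DHLW}.

How much is gained from other local restrictions? One well-studied restriction is to forbid an \emph{order-size pair} $(s,f)$, that is, to require that no $s$ vertices span exactly $f$ edges \cite{ABGMW,AGS}. Arnold, Gishboliner and Sudakov \cite{AGS} proved that for $s\ge5k^2$ and any $f$, an $N$-vertex $k$-graph with this property has a homogeneous set of size $(\log_{(k-2)}N)^{\Omega(1)}$. They observed that the number of logarithms is optimal when $f=\binom sk$. This leaves open how the answer depends on the number of edges.

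The basic form of this question goes back to a 1972 paper of Erd\H{o}s and Hajnal \cite{EH}. For $s>k\ge3$ and $1\le t\le\binom sk$, let $r_k(s,t;n)$ be the least $N$ such that every $N$-vertex $k$-graph has $s$ vertices spanning at least $t$ edges or an independent set of size $n$. The parameters $k,s,t$ are fixed and $n\to\infty$. We say that a function of $n$ has \emph{height} $L$ if it equals $\twr_L(n^{\Theta(1)})$. The following is the main conjecture of \cite{EH}; see also \cite[Section 5]{MSsurvey}.

\begin{conjecture}[Erd\H{o}s and Hajnal]\label{conj}
For all $s>k\ge3$ and $1\le L\le k-2$ there is a number $h_L=h_L^{(k)}(s)$ such that $r_k(s,h_L-1;n)$ has height $L$ and $r_k(s,h_L;n)$ has height $L+1$.
\end{conjecture}

Two parts of this conjecture are well understood. The first is the jump from polynomial to exponential growth, $L=1$, for which Erd\H{o}s offered \$500. After partial results of Conlon, Fox and Sudakov \cite{CFS}, it was settled by Mubayi and Razborov \cite{MR} for $k\ge4$ and by Ascoli, He and Yu \cite{AHY} for $k=3$. The second is the case $s=k+1$, where Erd\H{o}s and Hajnal predicted that $h_L=L+2$. Mubayi and Suk \cite{MS} and Mubayi, Suk and Zhu \cite{MSZ} confirmed this for all $L\le k-3$, and Bai, Hu, Liu and Wang \cite{BHLW} recently sharpened the power of $n$. As far as we know, when $s\ge k+2$ no $h_L$ with $L\ge2$ has been determined or shown to exist. Our first theorem does this for all but $O(s-k)$ values of $L$.

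\begin{theorem}\label{thm:exact}
Let $d\ge1$, $s=k+d$ and $40d\le L\le k-2d-5$. Then
\[
r_k\Big(s,\tbinom{L+d}{d};n\Big)\le\twr_L\big(n^{O(1)}\big)
\qquad\text{and}\qquad
r_k\Big(s,\tbinom{L+d}{d}+1;n\Big)\ge\twr_{L+1}\big(n^{\Omega(1)}\big).
\]
Moreover, Conjecture \ref{conj} holds with $h_L=\binom{L+d}{d}+1$ whenever $40d<L\le k-2d-5$.
\end{theorem}

For $d=1$ this is the known value $L+2$. If $d=o(\sqrt k)$, the theorem gives the exact height of $r_k(k+d,t;n)$ for a $1-o(1)$ proportion of all $t$. Some condition of the form $L=\Omega(d)$ is necessary, since the formula for $h_L$ is false when $L<d$ (see the remark after Lemma \ref{lem:upper}).

Our second theorem applies to every $s$. It locates the jumps up to a constant factor in the exponent of the edge density.

\begin{theorem}\label{thm:general}
Let $s>k\ge3$, $1\le t\le\binom sk$ and $1\le L\le k-1$, and put $\mu=(k-L)(s-k)/s$.
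\begin{enumerate}
\item[(a)] If $L\ge k/2$ and $t\le\exp(-4\mu)\binom sk$, then $r_k(s,t;n)\le\twr_L(n^{O(1)})$.
\item[(b)] If $t>8\exp(-\mu/100)\binom sk$, then $r_k(s,t;n)\ge\twr_{L+1}(n^{\Omega(1)})$.
\end{enumerate}
\end{theorem}

Thus for $t\le\frac12\binom sk$, the function $r_k(s,t;n)$ lies between two towers, both of height
\[
k-\Theta\Big(\min\Big\{k,\ \frac{s}{s-k}\,\ln\Big(\tbinom sk\big/t\Big)\Big\}\Big),
\]
where the implied constants are absolute. For example, if $s\ge2k$ and $t=\alpha\binom sk$ with $\alpha\le1/2$ fixed, then the height is $k-\Theta(\log(1/\alpha))$. By comparison, averaging the known constructions for $s=k+1$ only gives height about $\alpha k$. Returning to order-size pairs, we find that no choice of $f$ improves the theorem of \cite{AGS} by more than a bounded number of logarithms.

\begin{corollary}\label{cor:pairs}
Let $k>600$, $s\ge2k$ and $0\le f\le\binom sk$. For all large $N$ there is an $N$-vertex $k$-graph in which no $s$ vertices span exactly $f$ edges and every homogeneous set has size at most $(\log_{(k-600)}N)^{O(1)}$.
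\end{corollary}

We have not tried to optimize the constants. We do not settle Conjecture \ref{conj} in full. Apart from the previously known cases, it remains open for the lowest and the highest $O(s-k)$ jumps. In particular, once $s-k\ge k/42$ we only have the approximate answer of Theorem \ref{thm:general}.

\section{Proof of Theorem \ref{thm:exact}}

Section \ref{sec:prelim} collects the tools, and Section \ref{sec:overview} outlines the argument. The upper bound is proved in Section \ref{sec:upper} and the lower bound in Sections \ref{sec:construction} and \ref{sec:count}. For subsets of an ordered set, $A<B$ means that every element of $A$ precedes every element of $B$.

\subsection{Preliminaries}\label{sec:prelim}

We use two classical results.

\begin{theorem}[Erd\H{o}s and Rado \cite{ER}]\label{thm:ER}
Let $\ell\ge r\ge3$ and let $G$ be an $r$-graph on an ordered set of size at least $2^{\ell^{r-1}}$. Then there are a set $Z$ of $\ell$ vertices and an $(r-1)$-graph $G'$ on $Z$ such that an $r$-subset of $Z$ is an edge of $G$ if and only if its first $r-1$ elements form an edge of $G'$.
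\end{theorem}

\begin{theorem}[Erd\H{o}s \cite{Erdos}]\label{thm:box}
For all $j,s\ge2$ there is $\varepsilon>0$ such that, for large $v$, every $j$-graph with $v$ vertices and at least $v^{j-\varepsilon}$ edges contains a complete $j$-partite $j$-graph with parts of size $s$.
\end{theorem}

All sequences below consist of non-negative integers. The words \emph{increasing}, \emph{decreasing} and \emph{monotone} are meant strictly, and a one-term sequence counts as both increasing and decreasing. For $x\ne y$, let $\delta(x,y)$ be the largest $i$ such that the binary digits of weight $2^i$ in $x$ and $y$ differ. For a monotone sequence $\mathbf x=(x_1,\dots,x_u)$, put
\[
\partial\mathbf x=\big(\delta(x_1,x_2),\dots,\delta(x_{u-1},x_u)\big).
\]
We use the standard identity
\begin{equation}\label{eq:max}
\delta(x_p,x_{p'})=\max_{p\le i<p'}\delta(x_i,x_{i+1})\qquad(p<p').
\end{equation}
If $u\ge2$, the \emph{hull} of $\mathbf x$ is the shortest interval of the form $[i2^h,(i+1)2^h)$ that contains all its terms. The two halves of the hull cut $\mathbf x$ into a non-empty \emph{first part} and a non-empty \emph{second part}. The function $\delta$ takes the value $h-1$ across the two parts and smaller values within each part. A subsequence that meets both parts has the same hull as $\mathbf x$. The \emph{middle} of $\mathbf x$ is $(x_2,\dots,x_{u-1})$.

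\begin{definition}
A monotone sequence of length $u$ is \emph{balanced} if $u=1$, or if its first part has $\lceil u/2\rceil$ terms and both parts are balanced. It is \emph{special} if $u\ge4$, its middle is balanced, and its first and last terms lie outside the hull of its middle.
\end{definition}

The next three lemmas show that special sequences are unavoidable, rigid and rare. The first is a version of the familiar fact that a large binary tree is either deep or contains a large complete binary tree.

\begin{lemma}\label{lem:unavoidable}
Let $p\ge1$ and $k\ge4$. A monotone sequence of length at least $(2p)^k$ has either a subsequence $\mathbf y$ of length $p+1$ with $\partial\mathbf y$ monotone, or special subsequences of all lengths $4\le u\le k$.
\end{lemma}

\begin{proof}
Assume that the first alternative fails. We show by induction on $h$ that every subsequence of length at least $(2p)^h$ contains a balanced one of length $2^h$. The case $h=0$ is trivial. Let $h\ge1$ and $F=(2p)^{h-1}$. Cut the subsequence into its two parts. If one part has fewer than $F$ terms, set it aside and repeat with the other part.

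Suppose that this goes on for $2p-1$ rounds. Then $p$ of the parts set aside are on the same side. Choose one term from each of them and one from what remains. The hull shrinks in every round, so the chosen terms form a sequence $\mathbf y$ with $\partial\mathbf y$ monotone, a contradiction. Hence in some round both parts have at least $F$ terms. Each of them contains a balanced sequence of length $2^{h-1}$, and the union of these two is balanced.

An immediate induction shows that a balanced sequence of length $2^h$ has balanced subsequences of all lengths up to $2^h$. Now take a balanced sequence of length $2^k$. Choose a balanced subsequence of length $u-2$ in its second quarter, and add one term from the first quarter and one from the second half. The result is special.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\mathbf x$ be a special sequence of length $u$ and let $\mathbf y$ be a subsequence.
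\begin{enumerate}
\item[(a)] If $\mathbf y$ has more than $(u+3)/2$ terms, then the middles of $\mathbf x$ and $\mathbf y$ have the same hull.
\item[(b)] If $\mathbf y$ has more than $(u+5)/2$ terms, then $\partial\mathbf y$ is not monotone.
\end{enumerate}
\end{lemma}

\begin{proof}
The middle of $\mathbf y$ lies in the middle of $\mathbf x$, whose two parts have at most $(u-1)/2$ terms each. In (a) it therefore meets both parts. In (b) it has at least two terms in each part, so some entry of $\partial\mathbf y$ is larger than both of its neighbours.
\end{proof}

\begin{lemma}\label{lem:rare}
Let each element of a set $Y$ of size $u+q$ carry a non-negative integer label, with repetitions allowed. Fix a direction, increasing or decreasing. Call a subset of $Y$ balanced (special) if its labels are distinct and form a balanced (special) sequence when sorted in this direction. Then $Y$ has at most $8^q$ balanced $u$-subsets. If $u\ge2q+4$, then $Y$ has at most $8^q$ special $u$-subsets.
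\end{lemma}

\begin{proof}
We prove the first statement by induction on $u$. If $u\le2q+1$, there are only $\binom{u+q}{q}\le\binom{3q+1}{q}\le 8^q$ subsets of size $u$. If $u\ge2q+2$, any two balanced $u$-subsets share at least $u-q>\lceil u/2\rceil$ elements. Their intersection meets both parts of each of them, so they have the same hull. Let the two halves of this common hull contain the labels of $\lceil u/2\rceil+q_1$ and $\lfloor u/2\rfloor+q_2$ elements of $Y$. Then $q_1+q_2\le q$, and induction gives the bound $8^{q_1}8^{q_2}\le8^q$.

For the second statement, any two special $u$-subsets share at least $u-q>(u+3)/2$ elements. By Lemma \ref{lem:rigid}(a), their middles have the same hull $J$. Let $1+q_0$, $u-2+q_1$ and $1+q_2$ be the numbers of elements of $Y$ with labels before, inside and after $J$. The number of special $u$-subsets is at most $(1+q_0)8^{q_1}(1+q_2)\le8^q$.
\end{proof}

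\subsection{Proof overview}\label{sec:overview}

The number $\binom{L+d}{d}$ counts the $k$-subsets of a $(k+d)$-set that contain $k-L$ prescribed elements. Applying Theorem \ref{thm:ER} $L-1$ times produces this configuration at height $L$, as in the argument of Erd\H{o}s and Hajnal for $d=1$. The real task is to show that one further edge can be avoided at height $L+1$.

We start from a random $(k-L+1)$-graph of the kind used in \cite{CFS,MR} and step it up $L-1$ times. Stepping up only creates edges $\mathbf x$ for which $\partial\mathbf x$ is monotone. As in the work of Mubayi and Suk \cite{MS}, further edges are needed at each step to keep the independence number small. These edges must be unavoidable, and yet must have few copies among any $k+d$ vertices. Periodic patterns are unsuitable, because a few extra vertices create many shifted copies. We use special sequences instead.

The count cannot be done one step at a time, because the desired bound is false at small heights. We therefore treat all steps at once. Each edge consists of some unconstrained vertices at its two ends and a labelled \emph{core}. We show that a vertex has the same label in any two edges that share enough vertices on both sides of it. This yields a rigidity property for pairs of edges. A double counting argument then shows that the edges outside the extremal configuration are outnumbered by the edges of that configuration which they exclude.

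\subsection{Proof of Theorem \ref{thm:exact}: the upper bound}\label{sec:upper}

\begin{lemma}\label{lem:upper}
Let $1\le L\le k-1$ and let $s_0,s_1,\dots,s_{k-L}$ be non-negative integers with sum $s$. If $1\le t\le s_1\cdots s_{k-L}\binom{s_0}{L}$, then $r_k(s,t;n)\le\twr_L(n^{O(1)})$.
\end{lemma}

\begin{proof}
Put $j=k-L+1$, $K=2j^2n^j$ and $M=Kn^{C}$, where $C$ is a large integer depending on $k$ and $s$. Let $G$ be a $k$-graph on $\twr_L(n^{C'})$ ordered vertices with no independent set of size $n$, where $C'$ is large in terms of $C$. After $L-1$ applications of Theorem \ref{thm:ER}, we have a set $Z$ of $M$ vertices and a $j$-graph $G'$ on $Z$ such that a $k$-subset of $Z$ is an edge of $G$ exactly when its first $j$ elements form an edge of $G'$. Independent sets of $G'$ are independent in $G$. So every $n$-subset of $Z$ contains an edge of $G'$, and $G'$ has density at least $n^{-j}$.

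Split $Z$ into $K$ intervals of length $n^C$. At most a $j^2/K=n^{-j}/2$ proportion of the $j$-sets have two vertices in one interval. Hence there are $j$ intervals such that at least an $n^{-j}/2$ proportion of their transversals are edges of $G'$. Apply Theorem \ref{thm:box} to these edges. For large $C$ we obtain sets $V_1<\dots<V_j$ of size $s$ all of whose transversals are edges of $G'$. Choose $s_i$ vertices from $V_i$ for each $i<j$, and $s_0$ vertices from $V_j$. Every $k$-set with one vertex in each of $V_1,\dots,V_{j-1}$ and $L$ vertices in $V_j$ is an edge of $G$. So the chosen $s$ vertices span at least $t$ edges.
\end{proof}

Taking $s_1=\dots=s_{k-L}=1$ and $s_0=L+d$ proves the first inequality of Theorem \ref{thm:exact}, for every $1\le L\le k-1$. We remark that doubling $s_1$ and taking $s_0=L+d-1$ gives $2\binom{L+d-1}{L}$ edges, which is more than $\binom{L+d}{d}$ when $L<d$.

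\subsection{Proof of Theorem \ref{thm:exact}: the construction}\label{sec:construction}

We identify a finite set of non-negative integers with its increasing enumeration.

\begin{definition}
Let $m\ge0$ and let $\sigma\in\{+,-\}^m$ have $a$ plus signs and $b$ minus signs. A set $X$ with $|X|\ge m+1$ has \emph{signature} $\sigma$ if, for $1\le i\le m$, the sequence $\partial^iX$ is increasing when $\sigma_i=+$ and decreasing when $\sigma_i=-$. The \emph{core} of $X$ with respect to $\sigma$ is obtained by removing the first $a$ and the last $b$ elements of $X$. The \emph{label} of the $p$th element of the core is the $p$th term of $\partial^mX$.
\end{definition}

An initial segment of a signature of $X$ is again a signature of $X$. If $|X|\ge m+2$, then $X$ has at most one signature of length $m$. The sequence of labels is monotone, and its direction is determined by $\sigma$.

\begin{lemma}\label{lem:heredity}
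Suppose that $X$ has signature $\sigma\in\{+,-\}^m$, and let $X'\subseteq X$ with $|X'|\ge m+1$. Then $X'$ has signature $\sigma$, and every element of the core of $X'$ has the same label in $X'$ as in $X$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $\mathbf z=\partial^{m-1}X$. By induction, $\partial^{m-1}X'$ is the subsequence of $\mathbf z$ formed by the labels of the core of $X'$ with respect to $(\sigma_1,\dots,\sigma_{m-1})$. Suppose that $\sigma_m=-$. The last element of this core is then dropped, and an element with old label $z_p$ receives in $X$ the new label $\delta(z_p,z_{p+1})$. By \eqref{eq:max}, this equals $\delta(z_p,z_{p'})$ for every $p'>p$. So the element receives the same new label in $X'$. In particular $\partial^mX'$ is a subsequence of $\partial^mX$, and so it is decreasing. The case $\sigma_m=+$ is symmetric, with the first element dropped.
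\end{proof}

It follows that every non-empty subsequence of $\partial^mX$ equals $\partial^mX'$ for some $X'\subseteq X$ with signature $\sigma$. Indeed, we may keep the first $a$ elements of $X$, the last $b$ elements, and the elements carrying the chosen labels. We call this \emph{lifting} the subsequence.

Fix $1\le L\le k-5$, put $j=k-L+1\ge6$, and let $M$ be large. Assign to each ordered pair $(x,y)$ of distinct elements of $\{0,\dots,M-1\}$ a pair $\phi(x,y)=(p,p')$ with $1\le p<p'\le j$. Call a monotone sequence $(x_1,\dots,x_j)$ \emph{good} if $\phi(x_p,x_{p'})=(p,p')$ for all $p<p'$.

We can choose $\phi$ so that every monotone sequence of length $n_0=\lceil C_j\log M\rceil$ has a good subsequence. To see this, choose the values of $\phi$ independently and uniformly. In a fixed sequence of length $n_0$, we can greedily find $\Omega_j(n_0^2)$ subsequences of length $j$, any two of which share at most one term. These are good independently, each with probability $\binom j2^{-\binom j2}$. So none is good with probability $\exp(-\Omega_j(n_0^2))$. For large $C_j$, a union bound over the at most $M^{n_0}$ sequences applies.

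\begin{definition}\label{def:G}
The $k$-graph $G=G(k,L,M)$ has vertex set $\{0,\dots,\twr_L(M)-1\}$. A $k$-set $e$ is an edge if it has a signature $\sigma$ of some length $m\le L-1$ such that
\begin{itemize}
\item $m=L-1$ and $\partial^me$ is good, or
\item $m\le L-2$ and $\partial^me$ is special.
\end{itemize}
We call $\sigma$ the \emph{type} of $e$. The core of $e$ is taken with respect to its type, so it has $u=k-m\ge j$ elements.
\end{definition}

Note that $\delta(x,y)<M'$ whenever $x,y<2^{M'}$, so the terms of $\partial^{L-1}e$ lie in $\{0,\dots,M-1\}$. The type of an edge is unique, by the case $D=0$ of Lemma \ref{lem:type} below.

\begin{lemma}\label{lem:independence}
Every independent set of $G$ has size at most $(\log M)^{O(1)}$. Consequently, if no $s$ vertices of $G(k,L,M)$ span $t$ or more edges, for all large $M$, then $r_k(s,t;n)\ge\twr_{L+1}(n^{\Omega(1)})$.
\end{lemma}

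\begin{proof}
Put $p_{L-1}=n_0$ and $p_m=(2p_{m+1})^k$ for $0\le m<L-1$. We show by downward induction on $m$ that a set $X$ contains an edge if it has a signature of length $m$ and its core has at least $p_m$ elements. For $m=L-1$, lift a good subsequence of $\partial^mX$. For $m<L-1$, apply Lemma \ref{lem:unavoidable} to $\partial^mX$ with $p=p_{m+1}$. A special subsequence of length $k-m$ lifts to an edge. A subsequence $\mathbf y$ of length $p_{m+1}+1$ with $\partial\mathbf y$ monotone lifts to a set with a signature of length $m+1$ and a core of size $p_{m+1}$, and this set contains an edge by induction.

Every non-empty set has the empty signature, so independent sets have size less than $p_0=(\log M)^{O(1)}$. For the second statement, take $M=2^{\lceil n^c\rceil}$ with $c>0$ small.
\end{proof}

The following three lemmas contain everything we need about the local structure of $G$.

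\begin{lemma}\label{lem:type}
Let $e,e'$ be edges whose cores have sizes $u\ge u'$. If $|e\setminus e'|\le D$ and $u\ge2D+6$, then $e$ and $e'$ have the same type.
\end{lemma}

\begin{proof}
Let the types be $\sigma$ and $\sigma'$, of lengths $m\le m'$. The set $I=e\cap e'$ has at least $m+u-D\ge m+2$ elements. By Lemma \ref{lem:heredity}, both $\sigma$ and the first $m$ entries of $\sigma'$ are signatures of $I$, so they coincide. Suppose that $m<m'$. Then $\partial^me$ is special, and $\partial^mI$ is a subsequence of it with at least $u-D>(u+5)/2$ terms. By Lemma \ref{lem:rigid}(b), $\partial^{m+1}I$ is not monotone. This contradicts Lemma \ref{lem:heredity}, applied to $I\subseteq e'$ and the first $m+1$ entries of $\sigma'$.
\end{proof}

In the next two lemmas, $\sigma$ is a fixed type with $a$ plus signs and $b$ minus signs, $m=a+b$ and $u=k-m$.

\begin{lemma}\label{lem:first}
Let $e,e'$ be edges of type $\sigma$ with $|e\setminus e'|\le D$, where $u\ge2D+4$. Let $x$ be an element of the core of $e\cap e'$. Then $x$ is the first element of the core of $e$ if and only if it is the first element of the core of $e'$. The same holds for the last element. If $m=L-1$, then $x$ has the same position in the two cores.
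\end{lemma}

\begin{proof}
The core of $e\cap e'$ has at least $u-D>(u+3)/2$ elements, and by Lemma \ref{lem:heredity} each of them has the same label in $e$ and in $e'$. If $m=L-1$, take a second element $x'$ of this core. The value of $\phi$ on the labels of $x$ and $x'$, taken in the order of these two elements, records the position of $x$ in the core of $e$ and also in the core of $e'$.

If $m\le L-2$, then by Lemma \ref{lem:rigid}(a) the middles of $\partial^me$ and $\partial^me'$ have the same hull $J$. These two sequences also have the same direction. In either edge, $x$ is the first (last) element of the core exactly when its label comes before (after) $J$ in this direction.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $P<Y<Q$ be sets of vertices with $|P|=a$, $|Q|=b$ and $|Y|=u+q$, where $u\ge2q+4$. Then at most $8^q$ edges of type $\sigma$ have the form $P\cup Z\cup Q$ with $Z\subseteq Y$.
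\end{lemma}

\begin{proof}
Discard the elements of $Y$ that lie in no such edge; this only decreases $q$. By Lemma \ref{lem:heredity}, the label of $y\in Y$ in any such edge is its label in $P\cup\{y\}\cup Q$. So it does not depend on the edge. If $m\le L-2$, we are done by Lemma \ref{lem:rare}. If $m=L-1$, then Lemma \ref{lem:first} with $D=q$ shows that each $y\in Y$ has the same position in all the cores containing it. This partitions $Y$ into $u$ non-empty classes, and every core is a transversal of these classes. The product of the class sizes is at most $2^q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}: counting edges}\label{sec:count}

The exact bound comes from the following lemma on set systems.

\begin{lemma}\label{lem:exchange}
Let $d\ge0$ and $a\ge16d$. Let $Y$ be an ordered set with $|Y|\ge a+1+d$, and let $H$ consist of its first $a+1+d$ elements. Let $\mathcal F$ be a family of subsets of $Y$, each of size $|Y|-d$, with the following properties.
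\begin{enumerate}
\item[(i)] For $q\ge1$ and $T\subseteq H$ with $|T|=a+1+q$, at most $8^q$ members $F$ satisfy $F\cap H=T$.
\item[(ii)] If $F,F'\in\mathcal F$ and $x\in F\cap F'$ is preceded by at least $a$ elements of $F\cap F'$, then $x$ is the $(a+1)$st element of both $F$ and $F'$, or of neither.
\end{enumerate}
Then $|\mathcal F|\le\binom{a+1+d}{d}$.
\end{lemma}

\begin{proof}
For $0\le q\le d$, let $\mathcal F_q$ consist of the members with exactly $a+1+q$ elements in $H$. These families partition $\mathcal F$. Put $K=Y\setminus H$, and let $\mathcal N$ be the family of $(a+1)$-sets $S\subseteq H$ with $S\cup K\notin\mathcal F$. The members of $\mathcal F_0$ contain $K$, so
\[
|\mathcal F_0|=\binom{a+1+d}{d}-|\mathcal N|.
\]

Let $q\ge1$ and $F\in\mathcal F_q$. Let $S$ be an $(a+1)$-subset of $F\cap H$ other than the set of the first $a+1$ elements of $F$. Then $\max S$ is the $(a+1)$st element of $S\cup K$ but not of $F$, and it is preceded by $a$ common elements. By (ii), $S\in\mathcal N$. The number of such sets $S$ is
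\[
\binom{a+1+q}{q}-1\ge\binom{a+q}{q}\ge\frac{(a+1)^q}{q!}.
\]
On the other hand, a given $S\in\mathcal N$ extends to $\binom dq\le d^q/q!$ subsets of $H$ of size $a+1+q$. By (i), it lies in at most $8^qd^q/q!$ members of $\mathcal F_q$. Counting the pairs $(F,S)$ in two ways gives
\[
|\mathcal F_q|\le\Big(\frac{8d}{a+1}\Big)^q|\mathcal N|\le2^{-q}|\mathcal N|.
\]
Hence $\sum_{q\ge1}|\mathcal F_q|\le|\mathcal N|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The upper bound was proved in Section \ref{sec:upper}. For the lower bound, by Lemma \ref{lem:independence} it is enough to show that every set $X$ of $k+d$ vertices spans at most $\binom{L+d}{d}$ edges of $G=G(k,L,M)$.

Every core has at least $k-L+1\ge2d+6$ elements. So by Lemma \ref{lem:type}, all edges inside $X$ have the same type $\sigma$. Let $\sigma$ have $a$ plus signs and $b$ minus signs, and put $m=a+b\le L-1$ and $u=k-m$. The rest of the proof uses only Lemmas \ref{lem:first} and \ref{lem:ends}, which are symmetric under reversing the order. We may therefore assume that $a\ge b$.

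For an edge $e\subseteq X$, let $P$ be the set of its first $a$ elements and $Q$ the set of its last $b$ elements. Write $[z^i]$ for the coefficient of $z^i$. The number of $b$-sets $Q\subseteq X$ that skip exactly $\beta$ elements of $X$ after $\min Q$ is $[z^\beta](1-z)^{-b}$, with the convention that the empty set skips none. The analogous formula holds for $P$.

\medskip\noindent\textbf{Case 1:} $a<16d$. The number of pairs $(P,Q)$ with exactly $u+q$ elements of $X$ between them is $[z^{d-q}](1-z)^{-m}$. By Lemma \ref{lem:ends}, each such pair belongs to at most $8^q$ edges. For $q\le d$ we have $8^q\le(8d)^q/q!\le[z^q](1-z)^{-8d}$. So the number of edges inside $X$ is at most
\[
[z^d](1-z)^{-m-8d}=\binom{m+8d-1+d}{d}\le\binom{L+d}{d},
\]
because $m+8d<40d\le L$.

\medskip\noindent\textbf{Case 2:} $a\ge16d$. Fix a set $Q$ that skips $\beta\le d$ elements, and let $Y$ be the set of elements of $X$ before $Q$ (so $Y=X$ if $b=0$). Let $\mathcal F$ consist of the sets $e\setminus Q$, where $e\subseteq X$ is an edge whose last $b$ elements are $Q$. Each member of $\mathcal F$ omits exactly $d-\beta$ elements of $Y$. We check the conditions of Lemma \ref{lem:exchange}, with $d-\beta$ in place of $d$.

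The members with $F\cap H=T$ share their first $a$ elements. They all lie in $T\cup(Y\setminus H)$, which has $a+u+q$ elements when $|T|=a+1+q$. So (i) follows from Lemma \ref{lem:ends}. An element $x$ as in (ii) has at least $a$ common predecessors and the $b$ common successors in $Q$. It therefore lies in the core of the intersection of the two edges, and (ii) follows from Lemma \ref{lem:first}.

Hence $|\mathcal F|\le\binom{a+1+d-\beta}{d-\beta}=[z^{d-\beta}](1-z)^{-a-2}$. Summing over $Q$, the number of edges inside $X$ is at most
\[
[z^d](1-z)^{-a-b-2}=\binom{m+1+d}{d}\le\binom{L+d}{d}.
\]
This proves the lower bound.

\medskip
Finally, let $40d<L\le k-2d-5$ and $t=\binom{L+d}{d}$. Then $\binom{L-1+d}{d}<t<\binom{L+1+d}{d}$, and $r_k(s,t;n)$ is non-decreasing in $t$. The lower bound for $L-1$ and the upper bound for $L$ show that $r_k(s,t;n)$ has height $L$. The lower bound for $L$ and the upper bound for $L+1$ show that $r_k(s,t+1;n)$ has height $L+1$.
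\end{proof}

\section{Proof of Theorem \ref{thm:general} and Corollary \ref{cor:pairs}}

We use the same hypergraph $G$. When $s-k$ is large, edges of many types can occur in one $s$-set, so the count of Section \ref{sec:count} does not apply. However, edges that are close to each other still have the same type. We exploit this with a switching argument: changing a few vertices in the core of an edge produces many $k$-sets, and each of these arises from few edges.

\begin{lemma}\label{lem:density}
Let $s>k$, $L\ge1$ and $\mu=(k-L)(s-k)/s$, and suppose that $\mu\ge100$. Then every set $X$ of $s$ vertices spans at most $8\exp(-\mu/100)\binom sk$ edges of $G(k,L,M)$.
\end{lemma}

\begin{proof}
Put $d=s-k$ and $\theta=d/(100s)$. Let $e\subseteq X$ be an edge whose type has $a$ plus signs and $b$ minus signs, and whose core has size $u$. Define
\[
i=i(e)=\lfloor\theta u\rfloor.
\]
Since $u>k-L\ge100$, we have $\theta u\ge\mu/100\ge1$. Also $i\le u/100$ and $i\le d$. Let $P$ and $Q$ be the first $a$ and the last $b$ elements of $e$. Let $Y$ be the set of elements of $X$ between $P$ and $Q$, and write $|Y|=u+q$. Call $e$ \emph{tight} if $q<i$, and \emph{loose} otherwise.

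A \emph{switch} of $e$ is a $k$-set obtained by deleting $i$ elements of the core and adding $i$ new elements. The new elements are taken from $X\setminus e$ if $e$ is tight, and from $Y\setminus e$ if $e$ is loose. So $e$ has $\binom ui\binom di$ switches in the first case and $\binom ui\binom qi$ in the second. Let each edge $e$ distribute a total weight of $4^{i(e)}$ equally among its switches. We claim that every $k$-set $S\subseteq X$ receives weight at most $2$.

Suppose that $S$ is a switch of two edges $e,e'$ with core sizes $u\ge u'$. Then $|e\setminus e'|\le i(e)+i(e')\le2i(e)$, and $u\ge4i(e)+6$. By Lemma \ref{lem:type}, $e$ and $e'$ have the same type. Thus $a$, $b$, $u$ and $i$ are the same for all edges that send weight to $S$.

Consider first the tight edges $e$ that send weight to $S$. There are at most $\binom ki$ choices for $S\cap e$. Only core elements were deleted from $e$, so $P$ and $Q$ are the first $a$ and the last $b$ elements of $S\cap e$. This determines $Y$, and $|Y|<u+i$. By Lemma \ref{lem:ends}, at most $8^i$ choices remain for $e$. Using $(x/i)^i\le\binom xi\le(3x/i)^i$, the weight received from tight edges is at most
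\[
\frac{4^i\,8^i\binom ki}{\binom ui\binom di}\le\Big(\frac{96\,k\,i}{u\,d}\Big)^i\le\Big(\frac{96\,k}{100\,s}\Big)^i\le1.
\]

Next consider the loose edges $e$ that send weight to $S$. Here $P$ and $Q$ are the first $a$ and the last $b$ elements of $S$, so $Y$ and $q$ are determined by $S$. There are at most $\binom qi$ choices for the set $A=e\setminus S\subseteq Y\setminus S$. Given $A$, the core of $e$ lies in $(S\cap Y)\cup A$, which has $u+i$ elements. By Lemma \ref{lem:ends}, at most $8^i$ choices remain for $e$. The weight received from loose edges is therefore at most
\[
\frac{4^i\,8^i\binom qi}{\binom ui\binom qi}\le\Big(\frac{32\,i}{u}\Big)^i\le1.
\]

This proves the claim, so $\sum_e4^{i(e)}\le2\binom sk$. Every edge has $i(e)\ge\mu/100-1$, and hence $4^{i(e)}\ge\frac14\exp(\mu/100)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
In (b), the inequality $t\le\binom sk$ forces $\mu\ge100$. So (b) follows from Lemmas \ref{lem:independence} and \ref{lem:density}.

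For (a), put $d=s-k$. By Lemma \ref{lem:upper}, it suffices to find non-negative integers $s_0,\dots,s_{k-L}$ with sum $s$ such that
\[
s_1\cdots s_{k-L}\binom{s_0}{L}\ge\exp(-4\mu)\binom sk.
\]
If $s\le2k$, take $s_1=\dots=s_{k-L}=1$ and $s_0=L+d$. Since $L\ge k/2\ge s/4$,
\[
\binom{L+d}{L}\Big/\binom sk=\prod_{i=L+1}^{k}\frac{i}{i+d}\ge\exp\Big(-\frac{(k-L)d}{L}\Big)\ge\exp(-4\mu).
\]
If $s>2k$, place each of $s$ points independently into class $0$ with probability $L/k$, and into each of the classes $1,\dots,k-L$ with probability $1/k$. A given $k$-set has $L$ points in class $0$ and one point in each other class with probability
\[
\frac{k!}{k^k}\cdot\frac{L^L}{L!}=\prod_{i=L}^{k-1}\Big(1+\frac1i\Big)^{-i}\ge\exp(-(k-L))\ge\exp(-2\mu).
\]
For some outcome, the proportion of such $k$-sets is at least this large. Its class sizes are the required integers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
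Passing to the complement replaces $f$ by $\binom sk-f$ and preserves homogeneous sets, so we may assume that $f\ge\frac12\binom sk$. Let $L=k-600$. Since $s\ge2k$, we have $\mu\ge300$. Choose the least $M$ with $\twr_L(M)\ge N$, and take any $N$-vertex induced subgraph of $G(k,L,M)$. By Lemma \ref{lem:density}, any $s$ of its vertices span at most $8\exp(-3)\binom sk<f$ edges. In particular, its cliques have fewer than $s$ vertices. By Lemma \ref{lem:independence}, its independent sets have size at most $(\log M)^{O(1)}=(\log_{(L)}N)^{O(1)}$.
\end{proof}

\end{document}
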